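\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title{\textsf{Finite size corrections to the minimum bipartite matching cost
in Euclidean space}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M_N$ be the minimum sum of squared edge lengths of a bipartite matching
between two sets of $N$ independent uniform points. On the three-dimensional
unit torus we prove that $EM_N=\beta N^{1/3}+\zeta_3(1)/2\pi^2+o(1)$, where
$\zeta_3$ is the Epstein zeta function, as conjectured by Caracciolo, Lucibello,
Parisi and Sicuro. In the unit cube we find the first correction in every
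dimension $d\ge3$. It is $(2\pi)^{-1}\log N$ plus a constant for $d=3$, and a
positive multiple of $N^{1-3/d}$ for $d\ge4$.
\end{abstract}

\section{Introduction and statement of the result.}

\noindent Take $N$ red points $X_1,\ldots,X_N$ and $N$ blue points
$Y_1,\ldots,Y_N$ in the cube $[0,1]^d$ or in the flat torus $\R^d/\Z^d$. A
bipartite matching joins every red point by an edge to a blue point of its own.
Its cost with exponent $p$ is the sum of the $p$th powers of the lengths of the
edges. The points will be independent and uniformly distributed. We write
$M_N^{(p)}$ for the least possible cost, and $M_N=M_N^{(2)}$.

For $d\ge3$ the leading behaviour of this quantity is understood:
$EM_N^{(p)}/N^{1-p/d}$ has a positive limit. For $p=1$ this is the theorem of
Boutet de Monvel and Martin \cite{BM}; see also \cite{DY}. It was extended to
$p<d/2$ by Barthe and Bordenave \cite{BB} and to all $p\ge1$ by Goldman and
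Trevisan \cite{GT}. Huesmann and Wachtel \cite{HW} have recently shown that
several boundary conditions lead to the same limit.

The way in which the limit is approached is much less clear, although numerical
values of such constants are obtained by extrapolating in $N$ \cite{HBM}.
Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} proposed to treat the two
colours as opposite electric charges. For the quadratic cost on the torus they
predicted that $EM_N\sim(2\pi)^{-1}\log N$ when $d=2$, and that
\begin{equation}\label{clps}
EM_N=\beta(d)N^{1-2/d}+\frac{\zeta_d(1)}{2\pi^2}+o(1)
\end{equation}
when $d\ge3$. Here $\zeta_d$ is the analytic continuation of
$\zeta_d(z)=\sum_{n\in\Z^d\setminus\{0\}}|n|^{-2z}$.

The planar prediction, which sharpens the theorem of Ajtai, Koml\'os and
Tusn\'ady \cite{AKT}, was proved by Ambrosio, Stra and Trevisan \cite{AST}. Other
exponents \cite{AGGT} and the constant term \cite{Xu} have since been treated in
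the plane, and the fluctuations of $M_N$ about its mean have been studied in all
dimensions $d\ge2$ \cite{FM,Fe}. To our knowledge, no correction to the mean has been
identified for any $d\ge3$. The subadditivity inequality of \cite{BM} bounds the
relative error on one side by $N^{1/d-1/2}$, the square root of the order in
(\ref{clps}); further quantitative estimates of this kind are in \cite{GT,CGPT}.
There is also a more basic obstacle. Cutting the domain along a plane disturbs a
fraction $N^{-1/d}$ of the edges, and for $d=3$ this is already the size of the
term to be computed.

We prove (\ref{clps}) for $d=3$, and we determine the first correction in the
cube for every $d\ge3$.

\begin{theorem}\label{th1}
For each $d\ge3$ there are constants $\beta(d)>0$ and $\sigma(d)$ with the
following properties. If $d=3$, then
\begin{align*}
EM_N&=\beta(3)N^{1/3}+\frac{\zeta_3(1)}{2\pi^2}+O(N^{-1/80})
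&&\text{on the torus},\\
EM_N&=\beta(3)N^{1/3}+\frac{\log N}{2\pi}+\sigma(3)+O(N^{-1/80})
&&\text{in the cube}.
\end{align*}
If $d\ge4$, then $\sigma(d)>0$ and, for every $\epsilon>0$,
\begin{align*}
EM_N&=\beta(d)N^{1-2/d}+O(N^{1-4/d+\epsilon})&&\text{on the torus},\\
EM_N&=\beta(d)N^{1-2/d}+\sigma(d)N^{1-3/d}+O(N^{1-4/d+\epsilon})
&&\text{in the cube}.
\end{align*}
\end{theorem}

Numerically $\zeta_3(1)/2\pi^2=-0.4515\ldots$. For $d\ge4$ we do not obtain the
constant term in (\ref{clps}).

The main step is a way of cutting that costs less than the area of the cut. We
translate the red points slightly and use the response of the dual variables as
a new coordinate. In this coordinate the edges of an optimal matching are very
short on average, whatever the sample looks like far away. The construction is
analogous to the harmonic coordinates of homogenization theory \cite{Ko}, and
the aim of proving additivity beyond the order of the boundary is that of
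\cite{AKM}. Unlike the problems considered there, ours is a linear program and
has no ellipticity at the scale of the points. We also use displacements of the
points along an electric field, an idea taken from \cite{CLPS,AST}.

\section{Proof of Theorem \ref{th1}.}

It is enough to show that the mean cost at unit density, once the predicted
correction is subtracted, is close to a polynomial in the side of the domain
over a bounded range of ratios. This is due to the following lemma. Throughout,
$m_0=3d+6$.

\begin{lemma}\label{poly}
Let $F$ be continuous on $[1,\infty)$ and let $\tau>0$ not be an integer. Suppose
that for every large $R$ there is a polynomial $P_R$ of degree at most $d$ with
$F(mR)=P_R(mR)+O(R^\tau)$ for $m=2,\ldots,m_0$. Then there are constants $c_i$,
$\tau<i\le d$, such that the coefficient of degree $i$ in $P_R$ is
$c_i+O(R^{\tau-i})$, and $F(L)=\sum_{i>\tau}c_iL^i+O(L^\tau)$.
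\end{lemma}

\begin{proof}
If two such polynomials differ by $O(R^\tau)$ at $d+1$ of the points $mR$, their
coefficients of degree $i$ differ by $O(R^{\tau-i})$. We may therefore assume
that $P_R$ interpolates $F$ at $2R,\ldots,(d+2)R$. Its coefficients $c_i(R)$ are
then continuous, and $c_i(qR)-c_i(R)=O(R^{\tau-i})$ for $q=2,3$. For $i<\tau$
this gives $c_i(R)=O(R^{\tau-i})$. For $i>\tau$ the functions $c_i(2^jR)$ converge
locally uniformly as $j\to\infty$. The limit is continuous and unchanged when
$R$ is multiplied by $2$ or $3$, so it is constant. Now take $L=2R$.
\end{proof}

\paragraph{Notation.}
Let $R$ be large. A \emph{box} $D$ is a product of $d$ factors, each of which is
an interval $I_m=[0,mR]$ or a circle $S_m=\R/mR\Z$, with $1\le m\le m_0$
depending on the factor. We divide $D$ into cubic \emph{cells} of side $s=R/k$,
where $k$ and $s^d$ are integers. We choose $k$, and define $W$, by
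\[
k\asymp R^{1/13},\quad W=(sR)^{1/4}\quad(d=3),\qquad\qquad
k=1,\quad W=1\quad(d\ge4).
\]
All final errors will be at most $R^\epsilon\mathcal E$, where
\[
\mathcal E=W^2R^{d-2}\asymp
\begin{cases}R^{2-1/26},&d=3,\\ R^{d-2},&d\ge4.\end{cases}
\]
A \emph{free} sample of $D$ has $|D|$ independent uniform points of each colour.
A \emph{stratified} sample has $s^d$ independent uniform points of each colour in
every cell. We shall work with stratified samples first, and return to free
samples at the end.

As in \cite{EKY}, we write $A\prec B$, or $A=O_\prec(B)$, if for all
$\epsilon,K>0$ we have $P(|A|>R^\epsilon B)\le R^{-K}$ for large $R$, uniformly in
the deterministic parameters. Polynomially many such bounds hold simultaneously.
Our costs are bounded by powers of $R$, so these bounds pass to their
expectations. The letter $C$ denotes constants independent of $R$, and
$\av{f}{B}$ is the average of $f$ over $B$. We put
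$\omega_t(f)=\sup_{|x-y|\le t}|f(x)-f(y)|$.

Functions, points and matchings on $D$ are extended to $\R^d$ by periodicity in
the circle directions and by reflection in the interval directions. Smoothness
on $D$ means smoothness of the extension. Let $M(X,Y)$ be the minimum quadratic
cost in $D$. Linear programming duality gives \emph{potentials} $u,v$ on $D$ with
\begin{equation}\label{dual}
u(x)+v(y)\le|x-y|^2\qquad(x,y\in\R^d),
\end{equation}
and with equality on the edges $(x,y)$ of the optimal matching, where $x$ is the
red end. We choose them by a fixed measurable rule, in such a way that
\begin{equation}\label{ctr}
u(x)=\min_{y\ {\rm blue}}\big(|x-y|^2-v(y)\big),\qquad
v(y)=\min_{x\in\R^d}\big(|x-y|^2-u(x)\big),
\end{equation}
and $\min u=0$. Then $|u|,|v|\le\osc u\le CR^2$. Let $\ell$ be the supremum of
$|y-x|$ over all $x\in\R^d$ and all minimizers $y$ in the first formula. The
edges have length at most $\ell$, and $u$ is $2\ell$-Lipschitz.

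An \emph{$r$-bump} is a smooth function supported in a ball of radius $Cr$ whose
derivatives of order $j\le3$ are bounded by $Cr^{-j}$. Fix a smooth radial
probability density $\theta$ supported in the unit ball, and put
$\theta_r=r^{-d}\theta(\cdot/r)$ and $u_r=u*(\theta_r-\theta_{2r})$. By Newton's
theorem $\theta_1-\theta_2$ is the Laplacian of a compactly supported function.
Hence $u_r(z)/r$ and the components of $\nabla u_r(z)$ all have the form
\begin{equation}\label{coef}
[u,\psi]=r^{1-d}\int\nabla u\cdot\nabla\psi,\qquad\psi\text{ an $r$-bump}.
\end{equation}
For $r\le R$ we may sum $\psi$ over its images and regard it as a bump on $D$.
Solving Poisson's equation on $D$ shows that $u*\theta_R-\av{u}{D}$ has the same
representation, with $r=R$.

\paragraph{The length of the edges.}
Our first estimate is deterministic. Bounds of this type come from the regularity
theory of Goldman, Huesmann and Otto \cite{GHO}; the crude form that we need has
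a short direct proof.

\begin{lemma}\label{edges}
Suppose that Lebesgue measure on $D$ can be mapped onto the unit masses at the
red points, and also onto those at the blue points, with displacements at most
$\delta$, where $\delta\ge1$. Then $\ell\le C\delta\log^2R$.
\end{lemma}

\begin{proof}
We work in $\R^d$ and assume $\ell\ge32\delta$. If $y$ is a minimizer for $x$ in
(\ref{ctr}), then
\begin{equation}\label{semi}
u(x+h)\le u(x)-2(y-x)\cdot h+|h|^2\qquad(h\in\R^d).
\end{equation}
For $z\in\R^d$ let $\xi(z)$ be the edge vector at the red point to which $z$ is
mapped. Let $x,y$ be as in (\ref{semi}), let $e$ be the direction of $y-x$, and
let $t\ge\delta$. If $z\in B(x+6te,t)$, its red point is $x+h$ with
$|h-6te|\le2t$. Add (\ref{semi}) to the same inequality at $x+h$ with increment
$-h$. We get $(y-x)\cdot h\le\xi(z)\cdot h+|h|^2$, and so
$|y-x|\le2|\xi(z)|+16t$. Averaging over $z$,
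\begin{equation}\label{mono}
|y-x|\le16t+C\av{|\xi|}{B(x,7t)}.
\end{equation}
Let $K>A>1$ be constants to be chosen; until then $C$ does not depend on them.
Put $r_0=K\ell$, $\rho=r_0/A$ and $H=\sup_z\av{|\xi|^2}{B(z,r_0)}$. Taking
$t=\ell/32$ and $t=\delta$ in (\ref{mono}) gives
\begin{equation}\label{mono2}
\ell^2\le CK^dH,\qquad \av{|\nabla u|^2}{B(z,r_0)}\le C(H+\delta^2).
\end{equation}

Let $\psi$ be an $r$-bump with $r\ge\rho$. By (\ref{semi}),
$u(z+h)-u(z)\le-2\xi(z)\cdot h+|h|^2+4\delta\ell$ for all $z,h$. Integrate this
against $g$, the positive or negative part of $r\partial_i\psi$. As $g$ is
$C/r$-Lipschitz and $\ell\le r$, we obtain
\[
h\cdot\int g\,(\nabla u+2\xi)\le C(|h|^2+\delta\ell)r^d .
\]
The choice $|h|=\sqrt{\delta\ell}$ shows that $\nabla u$ may be replaced by
$-2\xi$ in $[u,\psi]$, with an error $C\sqrt{\delta\ell}$. The sum of
$\psi(y)-\psi(x)$ over the edges is $O(\delta r^{d-1})$, since the sum over each
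colour is within that distance of $\int\psi$. By Taylor's formula it differs
from $\int\xi\cdot\nabla\psi$ by at most
$C\delta r^{d-1}+Cr^{d-2}\ell A^{d/2}\sqrt H$. Thus
\[
|[u,\psi]|\le C\sqrt{\delta\ell}+C\ell A^{d/2}\sqrt H/r .
\]
Sum over $r=\rho,2\rho,\ldots$, stopping when $r\ge R^2$, at which point
$|\nabla u*\theta_r|\le C$. This gives
\begin{equation}\label{low}
\|\nabla u*\theta_\rho\|_\infty\le
C\sqrt{\delta\ell}\,\log R+CA^{1+d/2}K^{-1}\sqrt H .
\end{equation}

Fix $z$, and subtract from $u$ its mean on $B=B(z,4r_0)$. Let $0\le\chi\le1$ be
$C/r_0$-Lipschitz, equal to $1$ on $B(z,r_0+\delta)$ and to $0$ outside
$B(z,2r_0)$. On an edge, (\ref{semi}) with $h=y-x$ reads $|y-x|^2\le u(x)-u(y)$.
Summing over the edges,
\begin{align*}
\sum\chi(x)|y-x|^2&\le\sum\big[(\chi u)(x)-(\chi u)(y)\big]
+\sum\big(\chi(y)-\chi(x)\big)u(y)\\
&\le C\delta\ell r_0^d+Cr_0^{d-1}\sqrt H\,\big(\av{u^2}{B}^{1/2}+\delta\ell\big).
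\end{align*}
By (\ref{mono2}),
$\av{u^2}{B}^{1/2}\le C\rho(\sqrt H+\delta)+Cr_0\|\nabla u*\theta_\rho\|_\infty$.
Together with (\ref{low}) this yields
\[
H\le C\delta\ell+C\sqrt{H\delta\ell}\,\log R+C\big(A^{-1}+A^{1+d/2}K^{-1}\big)H .
\]
Choose $A$ and then $K$ so that the last term is at most $H/2$. Then
$H\le C\delta\ell\log^2R$, and (\ref{mono2}) finishes the proof.
\end{proof}

For $d\ge3$ and each $K$, the volume of a cube of volume $n$ can be mapped onto
$n$ independent uniform points of it with displacements at most
$C_K(\log n)^{1/d}$, except with probability $O(n^{-K})$ \cite{SY,GS}. For our
samples we therefore have
\begin{equation}\label{short}
\delta\prec1,\qquad\ell\prec1 .
\end{equation}
This remains true if all points are moved by a bounded distance.

\paragraph{The size of the potentials.}
In the next two lemmas $(X,Y)$ is a stratified sample of a box, except that $Y$
may have been translated by a fixed vector in the circle directions. We compare
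two ways of changing the red density: moving all the points a little, and moving
a few of them a long way.

\begin{lemma}\label{move}
Suppose that $\omega_t(u)\prec\Omega(t)$ for $1\le t\le s$, with $\Omega\ge1$
deterministic. Let $C\le r\le R$, $r_*=\min(r,s)$, $r_*^{1-d}\le a\le1$ and
$\rho=(r_*/a)^{1/d}$. Let $w$ be a deterministic smooth vector field on $D$,
tangent to the boundary and supported in a ball $B$ of radius $O(r)$, with
$w=O(a)$ and $\nabla w=O(a/r)$. Put $\Psi={\rm id}+w$. There is a function $u'$
with the law of $u$, defined on an extension of the probability space, such that
\[
M(\Psi X,Y)\ge M(X,Y)+\int_Dw\cdot\nabla u'
-O_\prec\Big(a^2r^d+r^{d/2}\Omega(r_*)+\frac{ar^d}{r_*}\Omega(\rho)\Big).
\]
\end{lemma}

\begin{proof}
The map $\Psi$ is a diffeomorphism of $D$ which fixes every point outside $B$.
Independently for each $i$, and independently of $Y$, couple $\Psi X_i$ maximally
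with a point $X_i'$ having the law of $X_i$. If one of $X_i,X_i'$ is outside $B$,
the two coincide. Let $u',v'$ be the potentials of $(X',Y)$. By (\ref{dual}),
\begin{equation}\label{conv}
M(\Psi X,Y)\ge M(X',Y)+\sum_Q\int u'\,d\nu_Q,\qquad
\nu_Q=\sum_{X_i\in Q}(\delta_{\Psi X_i}-\delta_{X_i'}),
\end{equation}
where $Q$ runs over the $O((r/r_*)^d)$ cells that meet $B$.

The measure $\nu_Q$ has total mass zero and is carried by a fixed set of diameter
$O(r_*)$. The Jacobian of $\Psi$ is $1+O(a/r)$ and the boundary of $Q$ moves by
$O(a)$. So the mean number of nonzero terms in $\nu_Q$ is $O(n)$, where
$n=ar_*^{d-1}=(r_*/\rho)^d\ge1$. For the dyadic subcubes $q$ of the cells, of a
given side $t$ with $\rho/2\le t\le r_*$, the Bernstein and Cauchy--Schwarz
inequalities give
\[
\sum_q|\nu_Q(q)-E\nu_Q(q)|\prec\sqrt{n(r_*/t)^d}+(r_*/t)^d\le Cn(\rho/t)^{d/2}.
\]
Any function $f$ is a telescoping sum of its averages on these cubes, plus a
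remainder bounded by $C\omega_\rho(f)$, and
$\omega_t(f)\le C(t/\rho)\omega_\rho(f)$. Therefore
$\int f\,d(\nu_Q-E\nu_Q)\prec n\,\omega_\rho(f)$, simultaneously for all $f$. We
apply this to $u'$ and sum over $Q$. The sum in (\ref{conv}) is then
\[
\int_D(u'\circ\Psi-u')+O_\prec\big(ar^d\Omega(\rho)/r_*\big).
\]
The integral is $\int_0^1\!\int_D w(x)\cdot\nabla u'(x+tw(x))\,dx\,dt$. A change
of variables and (\ref{short}) show that it equals
$\int w\cdot\nabla u'+O_\prec(a^2r^{d-1})$.

It remains to compare $M(X',Y)$ with $M(X,Y)$. Let $M^*(X,Y)$ be the supremum of
$\sum f(X_i)+\sum g(Y_j)$ over all pairs $f,g$ on $D$ that satisfy (\ref{dual})
and $\omega_{r_*}(f)\le R^\epsilon\Omega(r_*)$. By hypothesis $M^*=M$, except with
probability smaller than any power of $R$. Condition on $Y$, on the set of $i$
with $X_i\in B$, and on the other red points. These data are the same for $X$ and
$X'$. There remain $O_\prec(r^d)$ independent points, each of which can change
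$M^*$ by at most $CR^\epsilon\Omega(r_*)$. By Azuma's inequality, $M^*(X,Y)$ and
$M^*(X',Y)$ are both within $O_\prec(R^\epsilon r^{d/2}\Omega(r_*))$ of their
common conditional mean. Since $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{pot}
We have $\sup(|u|+|v|)\prec W$. Moreover, if $w$ is a constant vector in a circle
direction and $W/R\le|w|\le1$, then
\begin{equation}\label{shift}
M(X+w,Y)\ge M(X,Y)-O_\prec(|w|^2R^d).
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be an $r$-bump on $D$, and take $w=\pm ar\nabla\psi$ in Lemma
\ref{move}. If the $\xi_i$ are the optimal edge vectors of $(X,Y)$, keeping the
same pairs gives
\[
M(\Psi X,Y)\le M(X,Y)-2\sum w(X_i)\cdot\xi_i+O_\prec(a^2r^d).
\]
By Taylor's formula, (\ref{short}) and Bernstein's inequality,
\[
\sum\nabla\psi(X_i)\cdot\xi_i=\sum\psi(Y_j)-\sum\psi(X_i)+O_\prec(r^{d-2})
\prec r^{d/2-1}r_*+r^{d-2};
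\]
here we used that $\psi$ oscillates by $O(r_*/r)$ in a cell. Compare with Lemma
\ref{move}, for both signs, and divide by $ar^d$:
\begin{equation}\label{boot}
[u,\psi]\prec a+r^{-d/2}r_*+\frac{r^{-d/2}\Omega(r_*)}{a}+\frac{\Omega(\rho)}{r_*}.
\end{equation}
By (\ref{coef}) and a union bound over a fine grid, the same bound holds for
$\|u_r\|_\infty/r$ and $\|\nabla u_r\|_\infty$.

Let $\alpha=1/2$ if $d=3$, and let $\alpha\in(0,1/2]$ be arbitrary if $d\ge4$.
Suppose that $\Omega(t)=\min(t,\Lambda t^\alpha)$ is admissible for some
$\Lambda\ge1$; by (\ref{short}) this is so for $\Lambda=R$. Take
$a=\Lambda^{1/2}r_*^{\alpha-1}$. As $\alpha\ge2-d/2$, each of the first three
terms in (\ref{boot}) is at most $a$. Also $\rho\le r_*^{2/3}$, so
\[
\Omega(\rho)\le\rho^{\alpha/2}(\Lambda\rho^\alpha)^{1-\alpha/2}
\le\Lambda^{1-\alpha/2}r_*^\alpha .
\]
Hence $[u,\psi]\prec\Lambda^{1-\alpha/2}r_*^{\alpha-1}$. If $a>1$ or $r\le C$,
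this follows directly from (\ref{short}). Summing over the scales
$r=2^{-j}R\ge1$, we find for $1\le t\le s$ that
\[
\omega_t(u)\prec1+\Lambda^{1-\alpha/2}\sum_r\min(r,t)\,r_*^{\alpha-1}
\prec\Lambda^{1-\alpha/2}t^\alpha .
\]
So $\Lambda$ may be replaced by $\Lambda^{1-\alpha/2}$. Finitely many repetitions
bring $\Lambda$ below any given power of $R$. We conclude that
$\omega_t(u)\prec t^\alpha$ for $1\le t\le s$.

If $d\ge4$, then $s=R$ and $\alpha$ is arbitrary, so $\osc u\prec1$. If $d=3$ and
$r\ge s$, use (\ref{boot}) with $\Omega(t)=t^{1/2}$ and $a=s^{1/4}r^{-3/4}$. Then
$\rho=(sr)^{1/4}$, and
\[
\|u_r\|_\infty\prec(sr)^{1/4}+(r/s)(sr)^{1/8}\le CW,
\]
because $r/s\le k\asymp s^{1/12}$. Summing over $r$ gives $\osc u\prec W$.

For (\ref{shift}) use Lemma \ref{move} with $r=R$ and $a=|w|$, noting that
$\int w\cdot\nabla u'=0$. With $\Omega(t)=t^{1/2}$ for $d=3$ and $\Omega=1$ for
$d\ge4$, we have $R^{d/2}\Omega(s)\le\mathcal E\le|w|^2R^d$ and
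$k\,\Omega(\rho)\le CW\le C|w|R$.
\end{proof}

\paragraph{Cutting a box.}
We come to the main step. Let $D'$ be a product of $d-1$ factors of a box, and
take a stratified sample of the \emph{slab} $[0,R]\times D'$. We consider boxes
$I_m\times D'$ or $S_m\times D'$ with a stratified sample, one of whose $m$ slabs
is the given one. Fix a small $\epsilon>0$.

\begin{lemma}\label{cut}
One can assign weights $\phi\in[0,1]$ to the points of the slab, depending only
on the sample in the slab, with the following properties. Except with probability
smaller than any power of $R$, we have $\phi=0$ where $x_1\le R/3$ and $\phi=1$
where $x_1\ge2R/3$. For the optimal matching $\pi$ of any box as above,
\begin{equation}\label{tv}
\sum|\phi(x)-\phi(y)|\prec WR^{d-2+\epsilon},
\end{equation}
where the sum is over the edges of $\pi$ with $|x_1-R/2|\le R/4$.
\end{lemma}

\begin{proof}
Close the slab into the box $S_1\times D'$. Let $(X,Y)$ be its sample and $\pi_0$
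its optimal matching. Put $b=WR^{\epsilon-1}$, and let $u_\pm,v_\pm$ be the
potentials of $(X\pm be_1,Y)$ in this box. For red $x$ and blue $y$, with
distances taken in $\R\times D'$, define
\[
c_\pm(x,y)=\dist(x\pm be_1,y)^2-u_\pm(x\pm be_1)-v_\pm(y)\ge0,
\qquad c=\tfrac12(c_++c_-).
\]
In the average the terms linear in $b$ cancel. By Lemma \ref{pot},
\[
c(x,y)=\dist(x,y)^2-U(x)-V(y),\qquad\sup(|U|+|V|)\prec W,
\]
and by (\ref{shift}),
\begin{equation}\label{ref}
\sum_{\pi_0}c=M(X,Y)+b^2R|D'|-\tfrac12\sum_\pm M(X\pm be_1,Y)\prec b^2R^d .
\end{equation}
The difference of $c_+$ and $c_-$ defines our new coordinate. For red $x$ and
blue $y$ in the slab, put
\[
h(x)=x_1-\frac{u_+(x+be_1)-u_-(x-be_1)}{4b},\qquad
h(y)=y_1+\frac{v_+(y)-v_-(y)}{4b}.
\]
Then $h$ differs from the first coordinate by
$O_\prec(W/b)=O_\prec(R^{1-\epsilon})$, and
\begin{equation}\label{shrink}
|h(y)-h(x)|=\frac{|c_-(x,y)-c_+(x,y)|}{4b}\le\frac{c(x,y)}{2b}.
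\end{equation}

We now transfer (\ref{ref}) from $\pi_0$ to $\pi$. Fix an integer $J$, put
$t_j=R/4+jR/(8J)$ for $0\le j\le J$, and let $T_j$ be the sum of $c$ over the edges
of $\pi$ with $|x_1-R/2|\le t_j$. For $j<J$, let $\chi$ be the piecewise linear
function of $|h-R/2|$ that equals $1$ up to $t_j+R/(32J)$ and $0$ from
$t_{j+1}-R/(32J)$ on. Put $\chi=0$ outside the slab. Apart from an event of
negligible probability, $\chi(x)=1$ on the edges counted in $T_j$. Likewise, an
edge of $\pi$ or $\pi_0$ with $\chi\ne0$ at one of its ends lies inside the slab
and has $|x_1-R/2|\le t_{j+1}$.

For any matching $\pi'$, any weights $\chi$ and any functions $f,g$,
\begin{equation}\label{parts}
\sum_{\pi'}\chi(x)\big(f(x)+g(y)\big)=\sum_{\rm red}\chi f+\sum_{\rm blue}\chi g
+\sum_{\pi'}\big(\chi(x)-\chi(y)\big)g(y).
\end{equation}
Only the last sum depends on $\pi'$. Take $f=u-U$ and $g=v-V$, where $u,v$ are
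the potentials of $\pi$. Then $f(x)+g(y)\le c(x,y)$ in the slab, with equality on
the edges of $\pi$ under consideration, and $\sup|g|\prec W$. Comparing
(\ref{parts}) for $\pi$ and for $\pi_0$ gives
\[
T_j\le\sum_{\pi_0}c+O_\prec(W)\Big(\sum_\pi|\chi(x)-\chi(y)|
+\sum_{\pi_0}|\chi(x)-\chi(y)|\Big).
\]
By (\ref{shrink}), $|\chi(x)-\chi(y)|\le8Jc(x,y)/(bR)$. Since
$W/(bR)=R^{-\epsilon}$, we obtain
\[
T_j\prec b^2R^d+R^{-\epsilon}T_{j+1}.
\]
Trivially $T_J\prec WR^d$. If $J$ is large enough in terms of $\epsilon$, it
follows that $T_0\prec b^2R^d$.

Let $\phi$ be the piecewise linear function of $h$ that equals $0$ for
$h\le3R/8$ and $1$ for $h\ge5R/8$. By (\ref{shrink}), the sum in (\ref{tv}) is at
most $2T_0/(bR)\prec bR^{d-1}$, as required.
\end{proof}

A smooth weight would give $R^{d-1}$ in (\ref{tv}). The gain allows us to show
that the mean cost $\bar M(D)$ of a stratified sample of $D$ is almost additive.
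From here on, $\approx$ denotes equality up to $O(R^\epsilon\mathcal E)$ for
every $\epsilon>0$.

\begin{lemma}\label{add}
We have
\begin{align*}
\bar M(S_m\times D')&\approx\tfrac m2\,\bar M(S_2\times D')&&(2\le m\le m_0),\\
\bar M(I_m\times D')&\approx\bar M(I_1\times D')
+\tfrac{m-1}2\,\bar M(S_2\times D')&&(1\le m\le m_0).
\end{align*}
\end{lemma}

\begin{proof}
Let $\phi_j$ be the weight of Lemma \ref{cut} in the $j$th slab. To two
consecutive slabs we associate the \emph{window} $\chi$ that equals $\phi_j$ in
the first, $1-\phi_{j+1}$ in the second and $0$ elsewhere. In $I_m\times D'$ there
are also two end windows, namely $1-\phi_1$ in the first slab and $\phi_m$ in the
last. The windows add up to $1$, so the minimum cost is the sum of their costs
$\sum_\pi\chi(x)\dist(x,y)^2$.

Suppose that two boxes share a window $\chi$, together with the samples in the
slabs that carry it. Let $\pi,\pi'$ be their optimal matchings and $u,v$ the
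potentials of $\pi$. By (\ref{short}), the edges on which $\chi$ does not vanish
stay within these slabs and have the same length in both boxes. Use (\ref{dual}),
and then (\ref{parts}) with $f=u$ and $g=v$. Lemmas \ref{pot} and \ref{cut} give
\[
\sum_{\pi'}\chi(x)\dist(x,y)^2\ge\sum_{\pi'}\chi(x)\big(u(x)+v(y)\big)
=\sum_\pi\chi(x)\dist(x,y)^2+O_\prec(R^\epsilon\mathcal E).
\]
The roles of $\pi$ and $\pi'$ can be exchanged. So, up to the allowed error, the
mean cost of a window does not depend on the box that contains it. The box
$S_2\times D'$ has two ordinary windows with the same law, and $I_1\times D'$ has
just the two end windows. Counting windows proves the lemma.
\end{proof}

Apply Lemma \ref{add} in each direction in turn. With $\gamma=2^{-d}\bar M(S_2^d)$
and $2\le m\le m_0$, we get
\begin{equation}\label{multi}
\bar M(S_m^d)\approx\gamma m^d,\qquad
\bar M(I_m^d)\approx\sum_{j=0}^d\binom dj\Big(\frac{m-1}2\Big)^{d-j}
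\bar M(I_1^j\times S_2^{d-j}).
\end{equation}
The second polynomial in $m$ also has leading coefficient $\gamma$. Its next
coefficient is $d\,2^{1-d}\Gamma$, where, with $D'=S_2^{d-1}$,
\begin{equation}\label{wall}
\Gamma=\bar M(I_1\times D')-\tfrac12\bar M(S_2\times D')
\approx2\bar M(I_1\times D')-\bar M(I_2\times D').
\end{equation}
The last expression is the cost of a wall between two slabs. A rough lower bound
for it will suffice.

\begin{lemma}\label{pos}
If $d\ge4$, then $\Gamma\ge R^{d-3/2}$ for large $R$.
\end{lemma}

\begin{proof}
Match the two slabs $[0,R]\times D'$ and $[-R,0]\times D'$ separately, and put
$\lambda=R^{-\epsilon}$. We may translate the left sample by an independent
uniform element of $D'$. This changes the mean cost of the double slab by
$O(R^{d/2+\epsilon})$ only. Indeed, here $k=1$, and the translated sample can be
coupled with a stratified one so that they differ in $O_\prec(R^{d/2})$ points:
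given their numbers in the boundedly many intersections of old and translated
cells, the points of both are independent and uniform there. By (\ref{dual}), the
two costs then differ by $O_\prec(R^{d/2})$, provided that both pairs of
potentials are $O_\prec(1)$. This holds by Lemmas \ref{move} and \ref{pot}, whose
proofs use only that the cells are cubes of side $s$ which tile the box.

Call an edge $(x,y)$ \emph{grazing} if $|x_1|\le\lambda^4$, $|y-x|\le1/\lambda$,
and the component $\eta$ of $y-x$ parallel to the wall has $|\eta|\ge\lambda$. A
cylinder of radius $\lambda$ and height $2/\lambda$ contains a blue point with
probability $O(\lambda^{d-2})$. So by (\ref{short}) each slab has on average at
least $\lambda^4R^{d-1}$ grazing edges.

Take grazing edges $(x,y)$ on the right and $(x',y')$ on the left, and let $z$ be
the parallel component of $x-x'$. Call the pair \emph{useful} if
$\eta\cdot\eta'\le0$ and $|z+(\eta-\eta')/2|\le\lambda/4$. Exchanging the partners
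in a useful pair changes the cost by
\[
2(x-x')\cdot(y-y')\le2\big(\lambda^2/16-\lambda^2/4+8\lambda^3\big)
\le-\lambda^2/4 .
\]
The slabs are independent, and the law of the left one is invariant under the
translations and the central symmetry of $D'$. Hence the mean number of useful
pairs is at least $C^{-1}(\lambda^4R^{d-1})^2(\lambda/R)^{d-1}$. An edge belongs
to $O_\prec(\lambda^{-d})$ of them. Performing the exchanges in a maximal disjoint
family saves at least $R^{d-1-C\epsilon}$ on average. Take $\epsilon$ small and use
(\ref{wall}).
\end{proof}

\paragraph{Return to free samples.}
Let $D$ be the torus $S_m^d$ or the cube $I_m^d$, with side $L=mR$ and volume $N$.
A free sample of $D$ has mean cost $L^2EM_N$. Let $G_D$ be the Green function of
$-\Delta$ on functions of mean zero, with Neumann conditions in the cube. We shall
use the following consequence of (\ref{dual}) and of $\osc u\le C\ell R$: if two
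configurations with $\ell\prec1$ differ in $j$ points, their costs differ by
$O_\prec(jR)$.

\begin{lemma}\label{free}
We have $L^2EM_N\approx\bar M(D)+\mathcal H(D)$, where
\[
\mathcal H(D)=2s^{-d}\sum_{{\rm cells}\ Q}\int_Q\int_QG_D(x,y)\,dx\,dy .
\]
\end{lemma}

\begin{proof}
Let $(X,Y)$ be a free sample. Define $f$ and $g$, constant on each cell, by
letting $(1+f)s^d$ and $(1+g)s^d$ be its numbers of red and blue points there.
Then $f,g\prec s^{-d/2}$. The multinomial covariances give
$E\|f-g\|_{-1}^2=\mathcal H(D)$, where $\|f\|_{-1}^2=\iint G_D(x,y)f(x)f(y)$. Solve
$-\Delta\Phi_f=f*\theta$ on $D$, and put $\Psi_f={\rm id}+\nabla\Phi_f$; do the
same for $g$. The usual bounds on the derivatives of the Green function give
\[
\nabla\Phi_f\prec a:=Rs^{-d/2},\qquad\nabla^2\Phi_f\prec s^{-d/2},
\]
uniformly on $D$, and $a$ is a negative power of $R$. Let $(X^\circ,Y^\circ)$ be a
stratified sample independent of $f,g$.

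We first couple $\Psi_fX^\circ$ with $X$, conditionally on $f$ and $g$. The image
of Lebesgue measure under $\Psi_f$ has density $1+f+O_\prec(s^{-d})$ at distance
more than $2$ from the boundaries of the cells, and $1+O_\prec(s^{-d/2})$
elsewhere. Its distance from $1+f$ in $L^1$ is thus $O_\prec(k^ds^{d/2-1})$. Divide
$D$ into the $O(k^d)$ nonempty sets $Q\cap\Psi_fQ'$, where $Q,Q'$ are cells. Those
with $Q\ne Q'$ have volume $O_\prec(as^{d-1})$. In both samples, the number of
points in any one of the sets is therefore binomial with variance
$O_\prec(as^{d-1})$. Given these numbers, the points in each set are independent,
with laws proportional to the two densities. We couple as many of them as
possible maximally, and do the same for the blue points. The two configurations
then differ in
\[
O_\prec\big(k^d\sqrt{as^{d-1}}+k^ds^{d/2-1}\big)
\]
points. Multiplied by $R$, this is $O_\prec(k^{9/2}s^{7/4})$ for $d=3$ and
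$O_\prec(R^{d/2})$ for $d\ge4$. For $d=3$ we have $k\asymp s^{1/12}$ and
$\mathcal E=k^{3/2}s^2$. So in all cases
\[
M(X,Y)=M(\Psi_fX^\circ,\Psi_gY^\circ)+O_\prec(\mathcal E).
\]

Put $\Phi=\Phi_f-\Phi_g$. If $|y-x|\prec1$, Taylor's formula gives
\[
|\Psi_gy-\Psi_fx|^2=|y-x|^2+2\Phi(x)-2\Phi(y)+|\nabla\Phi(x)|^2
+O_\prec(s^{-d/2}).
\]
The three middle terms have the same sum for every matching. By (\ref{short}) the
formula applies to the optimal matching before the displacement, and also to the
one after it. Using $\delta\prec1$ to replace the sum of $|\nabla\Phi|^2$ by an
integral, we get
\begin{align*}
M(\Psi_fX^\circ,\Psi_gY^\circ)={}&M(X^\circ,Y^\circ)
+2\sum_i\big(\Phi(X_i^\circ)-\Phi(Y_i^\circ)\big)\\
&+\int_D|\nabla\Phi|^2+O_\prec(R^ds^{-d/2}).
\end{align*}
The sum has mean zero. The integral is $\|(f-g)*\theta\|_{-1}^2$, which differs
from $\|f-g\|_{-1}^2$ by at most $CR\|f-g\|_2^2\prec Rk^d$. Both error terms are
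$O_\prec(\mathcal E)$, and we conclude by taking expectations.
\end{proof}

If $d\ge4$, then $\mathcal H(D)=O(R^2)$, which is negligible. Let $d=3$. The Green
function $G_L$ of the torus of side $L$ satisfies
\[
G_L(x)=\frac1{4\pi|x|}+\frac{g_0}{L}+O\Big(\frac{|x|^2}{L^3}\Big),\qquad
g_0=\int_0^\infty\big(\Theta(t)-1-(4\pi t)^{-3/2}\big)\,dt,
\]
where $\Theta(t)=\sum_{n\in\Z^3}e^{-4\pi^2|n|^2t}$. The Mellin transform of the
last integrand is $(4\pi^2)^{-z}\zeta_3(z)$ times Euler's gamma function, for
$0<{\rm Re}\,z<3/2$. So $g_0=\zeta_3(1)/4\pi^2$. Let $\kappa$ be the mean of
$1/(4\pi|x-y|)$ over pairs of points of the unit cube. For the torus we obtain
\begin{equation}\label{Htorus}
\mathcal H(D)=\frac{2\kappa}{s}L^3+\frac{\zeta_3(1)}{2\pi^2}L^2+O(s^2).
\end{equation}

In the cube, $G_D(x,y)=\sum_\iota G_{2L}(x-\iota y)$, where $\iota$ runs over the
eight changes of sign of the coordinates. The identity contributes
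$2\kappa L^3/s+g_0L^2+O(s^2)$ to $\mathcal H(D)$. If $\iota$ changes one sign, the
kernel has two Coulomb singularities, one at each of two opposite faces. In the
$i$th layer of cells from such a face, $i\ge0$, the singular part has average
\[
\frac1s\Big(\frac1{4\pi(2i+1)}+\kappa_i\Big),\qquad\kappa_i=O((1+i)^{-2}),
\]
with $\kappa_i$ independent of $s$ and $L$. Summing over the layers, each of the
six faces contributes
$(4\pi)^{-1}L^2\log(L/s)+{\rm const}\cdot L^2+O(Ls)$. The regular part gives a
Riemann sum equal to ${\rm const}\cdot L^2+O(Ls)$. If $\iota$ changes two or three
signs, then $G_{2L}(x-\iota x)$ is singular only on edges or at corners of the
cube, and its integral is ${\rm const}\cdot L^2$. Replacing the contribution of a
cell at distance $is$ from the singular set by the corresponding part of this
integral makes an error $O(s^2(1+i)^{-2})$. These errors add up to $O(Ls\log L)$.
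Hence, for an absolute constant $g_1$,
\begin{equation}\label{Hcube}
\mathcal H(D)=\frac{2\kappa}{s}L^3+\frac3{2\pi}L^2\log\frac Ls+g_1L^2+O(Ls\log L).
\end{equation}
The remainders in (\ref{Htorus}) and (\ref{Hcube}) are $O(\mathcal E)$.

We can now conclude. Extend $EM_N$ to real $N$ by linear interpolation, and let
$F(L)=L^2EM_{L^d}$. When $d=3$, subtract from $F$ the term
$\zeta_3(1)L^2/2\pi^2$ for the torus, and the term $(3/2\pi)L^2\log L$ for the
cube. For an arbitrary large $R$, choose $k$ as above and round $(R/k)^d$ down to
an integer. This changes each of the numbers $(mR)^d$ by $O(k^d)$. By the remark
before Lemma \ref{free}, it changes $F(mR)$ by $O(k^dR^{1+\epsilon})$, which is
negligible.

The side $s$ of the cells does not depend on $m$. Therefore (\ref{multi}), Lemma
\ref{free}, (\ref{Htorus}) and (\ref{Hcube}) show that $F$ satisfies the
hypothesis of Lemma \ref{poly}, with $\tau=2-1/26+\epsilon$ for $d=3$ and
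$\tau=d-2+\epsilon$ for $d\ge4$. For the torus $P_R$ is a multiple of $L^d$, and
for the cube it has the same leading coefficient. Thus
\[
F(L)=\beta(d)L^d+O(L^\tau),\qquad F(L)=\beta(d)L^d+\sigma(d)L^{d-1}+O(L^\tau)
\]
for the torus and the cube respectively. Dividing by $L^2$ and putting
$L=N^{1/d}$ gives the four expansions. Each edge is at least as long as the
distance from its red end to the nearest blue point, so $\beta(d)>0$. Finally,
for $d\ge4$ Lemma \ref{poly} also gives
\[
d\,2^{1-d}\,\Gamma R^{1-d}=\sigma(d)+O(R^{-1+\epsilon}),
\]
which is compatible with Lemma \ref{pos} only if $\sigma(d)>0$. This completes
the proof of Theorem \ref{th1}.

\section{Concluding remarks.}

\noindent 1) On the four-dimensional torus our remainder $O(N^\epsilon)$ agrees
with the order predicted by (\ref{clps}), up to the factor $N^\epsilon$. For
$d\ge5$ it is larger than predicted. The cutting argument loses $W^2R^{d-2}$, and
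$W$ cannot be taken smaller than $1$, since the potentials vary by that much
between neighbouring points. The exponent $1/80$ in dimension $3$ has not been
optimized.

\noindent 2) The logarithm in the three-dimensional cube is the energy of
interaction of each charge with its mirror image in a nearby face. This energy
decreases like the power $2-d$ of the distance to the face. For $d\ge4$ it is
integrable at infinity and is absorbed into $\sigma(d)$. We have no formula for
$\sigma(d)$ or $\beta(d)$.

\noindent 3) Our results do not cover the length functional $p=1$ of \cite{BM}.
For the quadratic cost, the first variation under a gradient displacement is,
up to a small error, independent of the matching. We used this in Lemmas
\ref{edges}, \ref{pot} and \ref{free}, and it fails for other exponents. It is
natural to expect the same expansions for them, with the Coulomb terms multiplied
by a constant depending on $p$.

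\end{document}
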